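# The string orientation of equivariant topological modular forms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that genuinely equivariant topological modular forms have Thom isomorphisms for string vector bundles, for all compact Lie groups. The space of coherent, natural, multiplicative systems of such isomorphisms is contractible. This gives the equivariant sigma orientation conjectured by Lin and Yamashita and the twists by $H^4(BG;\mathbb Z)$ predicted by Lurie. For simple, simply connected $G$ we compute the twisted theory integrally at every level; at positive level it is the module of loop group characters. We also obtain a canonical $\mathbb E_\infty$-map $MString\to \mathrm{TMF}$, and show that it vanishes on Cayley plane bundles at all primes.

## 1. Introduction

Equivariant elliptic cohomology has long been expected to have three features: Thom isomorphisms for string bundles, twists by levels in $H^4(BG;\mathbb Z)$, and coefficients given by characters of the loop group. Ganter's derivation of the Weyl–Kac formula [Ga] rests on the complex-analytic form of this picture. There, the Thom sheaf of a representation of a connected group is the Looijenga line bundle of its first Pontryagin class. We establish all three features integrally, for the universal theory TMF.

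### Previous results

- Nonequivariantly, Ando, Hopkins and Strickland constructed the sigma orientation [AHS]. Ando, Hopkins and Rezk showed that the Witten genus lifts to an $\mathbb E_\infty$-map $MString\to \mathrm{tmf}$ [AHR].
- In characteristic zero, equivariant versions are due to Ando [An2], Ando–Greenlees [AG], Ganter [Ga] and Berwick-Evans–Tripathy [BT].
- Integral equivariant TMF was outlined by Lurie [Lu] and constructed in [GM, GLP, LMN]. Lurie [Lu, §5] also sketched its twists by $H^4$ ("2-equivariance") and their relation to loop groups and string orientations. To my knowledge no proof has appeared. For tori, a construction of the individual twisting line bundles is sketched in [GKMP].
- Lin and Yamashita [LY], partly with Meier, constructed an integral equivariant sigma orientation for a restricted class of groups. They conjectured its existence for all compact Lie groups, and their orthogonal elliptic genera are conditional on this. They also treat the twisted theories of unitary and symplectic groups, using results announced by Gepner and Meier, among them dualizability.

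### Statements

Let $\mathrm{Glo}$ be the global orbit $\infty$-category. It has an object $\mathbf BG$ for each compact Lie group, and $\mathrm{Map}(\mathbf BH,\mathbf BG)=\mathrm{Hom}(H,G)_{hG}$. Let $\mathrm{Tor}\subset\mathrm{Ab}$ be the full subcategories of tori and of abelian groups. A $G$-space $X$ defines a presheaf $X/\!/G$, whose value at the trivial group is $X_{hG}$. For a presheaf $\mathcal X$, put
$$\mathcal C(\mathcal X)=\lim_{\mathbf BA\to\mathcal X,\ A\text{ abelian}}\mathrm{Mod}_{\mathrm{TMF}_A}(\mathrm{Sp}^A).$$
As usual, the nonabelian theory is Kan extended from abelian groups. Thus the genuine $G$-spectrum $\mathrm{TMF}_G$ is the image of the unit under the right adjoint of $\mathrm{Sp}^G\to\mathcal C(\mathbf BG)$.

We use the following presheaves of connective spectra.

- $\mathbf{pic}(\mathbf BG)$ is the Picard spectrum of $\mathcal C(\mathbf BG)$.
- $\mathbf{ko}(\mathbf BG)$ is the group completion of the topological groupoid of real representations of $G$.
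- $\nabla M(\mathbf BG)=\tau_{\ge0}\,\mathrm{map}(BG_+,M)$, for a spectrum $M$. We write $\mathbf h_n=\nabla\Sigma^n\mathbb Z$.

The Borel construction gives a map $\mathbf{ko}\to\nabla ko$. Let $\mathbf{bspin}$ and $\mathbf{bstring}$ be the connective fibres of $\mathbf{ko}\to\nabla\tau_{\le2}ko$ and $\mathbf{ko}\to\nabla\tau_{\le4}ko$. We identify $\pi_4ko$ with $\mathbb Z$ by $\lambda=p_1/2$. The equivariant $J$-homomorphism is
$$j:\mathbf{ko}\to\mathbf{pic},\qquad V\mapsto\mathrm{TMF}\otimes S^V .$$

**Theorem A.**

1. *The space of null-homotopies of $j|_{\mathbf{bstring}}$ is contractible.*
2. *The space of factorizations of $j$ as $\mathbf{ko}\to\nabla\tau_{\le4}ko\xrightarrow{\ \mathcal L\ }\mathbf{pic}$ is contractible.*
3. *The space $\mathrm{Map}(\mathbf h_4,\mathbf{pic})$ is discrete and infinite cyclic, generated by the restriction of $\mathcal L$.*

Explicitly, let $G$ be any compact Lie group and $X$ any $G$-space. Each map $\tau:X_{hG}\to\Omega^\infty\tau_{\le4}ko$ defines an invertible object $\mathcal L(\tau)\in\mathcal C(X/\!/G)$. For a $G$-vector bundle $V$ we have $\mathrm{TMF}\otimes S^V\simeq\mathcal L([V_{hG}])$. A string structure on $V_{hG}$ therefore gives a genuine Thom isomorphism
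$$\mathrm{TMF}_G^{*}(X)\cong\widetilde{\mathrm{TMF}}{}_G^{\,*+\operatorname{rk}V}(X^V),$$
coherently compatible with sums, pullbacks and change of groups.

A *chart* is the $\mathbb E_\infty$-ring $R$ attached to a connected affine scheme that is étale over $\mathcal M_{ell}$ and on which $\omega$ is trivial. Thus $\pi_*R=R_0[u^{\pm1}]$, where $R_0$ is a domain, smooth over $\mathbb Z$.

Now let $G$ be simple and simply connected, with rank $r$, Weyl group $W$ and dual Coxeter number $g$. Let $c\in H^4(BG;\mathbb Z)$ be the positive generator, and put $\mathrm{TMF}^G(k)=\mathrm{map}(\mathbf 1,\mathcal L(kc))$. Let $n_k$ be the number of irreducible positive energy representations of $LG$ at level $k$. Over a chart, let $Y$ be the tensor product of the coroot lattice with the elliptic curve, and let $\Theta$ be Looijenga's line bundle on $Y$.

**Theorem B.** *The TMF-module $\mathrm{TMF}^G(k)$ is dualizable. For every chart $R$:*

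1. *If $k\ge0$, then $\pi_*(R\otimes_{\mathrm{TMF}}\mathrm{TMF}^G(k))\cong H^0(Y,\Theta^k)^W[u^{\pm1}]$. This is projective of rank $n_k$. The unit $\mathrm{TMF}\to\mathrm{TMF}^G(0)$ is an equivalence.*
2. *If $-g<k<0$, then $\mathrm{TMF}^G(k)=0$.*
3. *If $k\le-g$, then $\pi_*(R\otimes_{\mathrm{TMF}}\mathrm{TMF}^G(k))$ is projective of rank $n_{-k-g}$, concentrated in degrees congruent to $r$ modulo $2$.*

No prime is inverted. Over $\mathbb C$ and over the Tate curve, $H^0(Y,\Theta^k)^W$ is the module spanned by the Weyl–Kac characters of level $k$; see [An1, Ga].

**Corollary C.**

1. *Theorem A determines a canonical $\mathbb E_\infty$-map $\sigma:MString\to\mathrm{TMF}$. Over each chart it restricts on $MU\langle6\rangle$ to the orientation of [AHS]. Its genus is the Witten genus.*
2. *Let $M$ be the total space of an $\mathbb OP^2$-bundle with structure group $F_4$ over a closed manifold. Then $\sigma(M)=0$ in $\pi_*\mathrm{TMF}$, for every string structure on $M$.*

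Part 2 was known for the Witten genus, and hence away from $6$; see [Mc]. The construction in [AHR] does not single out one $\mathbb E_\infty$-lift of the Witten genus. Theorem A proves the Lin–Yamashita conjecture with $\sigma$ as the underlying nonequivariant orientation. I do not prove that $\sigma$ lifts to connective tmf.

### Method

Section 3 shows that $\mathrm{Map}(\mathbf{bspin},\mathbf{pic})$ and its unitary analogue $\mathrm{Map}(\mathbf{bsu},\mathbf{pic})$ are the discrete group $\mathbb Z$. The main step is to factor the generator through $\mathbf h_4$. Discreteness forces it to factor through $\mathbb Z\otimes_{\mathbf{ku}}\mathbf{bsu}$. On tori, this differs from $\mathbf h_4$ by polynomial functors of the character lattice. Sections 4 and 5 show, one chromatic height at a time, that elliptic homology does not see the difference.

Using Looijenga's theorem to construct orientations is an idea of Ando [An2]. Deducing the orientation from twists by $H^4$ is an idea of Lurie [Lu].

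## 2. Preliminaries

Since $\mathbf{pic}$ is right Kan extended from Ab, we may work with presheaves on Ab. All presheaves of spectra are connective, and $\mathrm{Map}$ denotes a mapping space. Spaces and spectra are regarded as constant presheaves. We write $\mathrm{Pic}=\Omega^\infty\mathbf{pic}$.

Connective spectra are grouplike commutative monoids. Hence
$$\mathrm{Map}(F,F')\ \text{ is a limit of the spaces }\ \mathrm{Map}_*\big((\Omega^\infty F)^s,(\Omega^\infty F')^t\big).\tag{2.1}$$

### 2.1 Results used

Let $E$ be the universal oriented elliptic curve, and put $E_A=\mathrm{Hom}(\widehat A,E)$.

**(F1)** [GM, GLP, LMN] The $E_A$ form a functor on Ab. There is an Ab-global $\mathbb E_\infty$-ring TMF whose $A$-fixed points are naturally $\Gamma(E_A,\mathcal O)$.

**(F2)** There is a symmetric monoidal equivalence $\mathcal C(\mathbf BT)\simeq\mathrm{QCoh}(E_T)$, natural in $\mathbf BT\in\mathrm{Tor}$. It carries the dual of $T/A_+$ to $\mathcal O_{E_A}$. For a nontrivial character $\chi$, it therefore carries $S^\chi$ to $\mathcal O(D_\chi)$, where $D_\chi=\ker(\chi:E_T\to E)$.

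For (F2), see [LMN, Theorem A and the discussion after Theorem C]. The right adjoint of the functor $\mathrm{Sp}^T\to\mathrm{QCoh}(E_T)$ constructed there is conservative, because the Thom sheaves include all powers of a relatively ample line bundle. So [MNN, Proposition 5.29] applies.

**(F3)** [MM] Global sections give an equivalence $\mathrm{QCoh}(\mathcal M_{ell}^{or})\simeq\mathrm{Mod}_{\mathrm{TMF}}$.

For a chart $R$, put $R_A=R\otimes_{\mathrm{TMF}}\mathrm{TMF}_A$. Choose an affine étale cover of $\mathcal M_{ell}$ that trivializes $\omega$. The terms of its Čech nerve are finite disjoint unions of charts. By (F3), $\mathcal C$ and $\mathbf{pic}$ are the totalizations of their base changes to this nerve.

**Until Section 6 we fix a chart $R$, and $E$, $\mathcal C$ and $\mathbf{pic}$ denote the base changes to $R$.**

### 2.2 Descent

Call a compact abelian group $A$ *small* if $\pi_0A$ is generated by two elements. Call a monomorphism of presheaves *dense* if it is an equivalence at every small group. The next lemma follows the method of [MNN].

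**Lemma 2.1.** *The functor $\mathcal C$ inverts dense monomorphisms. Hence so does $\mathrm{Map}(-,\mathbf{pic})$ on presheaves of spectra.*

*Proof.* We first show that the geometric fixed points $\Phi^BR_B$ vanish if $B$ is not small. Choose a surjection $B\to(\mathbb Z/p)^3$ and an embedding of $B$ in a torus $T$. Extend the resulting $p^3-1$ nontrivial characters $\chi$ to $T$, and let $V$ be their sum.

Since $V^B=0$, the ring $\Phi^BR_B$ is an algebra over $(R_B\otimes S^{\infty V})^B$. By (F2), the latter is the ring of functions on $E_B\setminus\bigcup D_\chi$. A geometric point of this scheme would embed $(\mathbb Z/p)^3$ in the points of an elliptic curve. So the scheme is empty, and both rings vanish.

Next let $U$ be a finite $A$-set in which every small subgroup has a fixed point. Geometric fixed points are jointly conservative, so tensoring with the dualizable algebra $D(U_+)$ is conservative on $\mathcal C(\mathbf BA)$. By [BDS], $\mathcal C(U^n/\!/A)$ is the category of $D(U^n_+)$-modules in $\mathcal C(\mathbf BA)$. The Barr–Beck–Lurie theorem gives $\mathcal C(\mathbf BA)\simeq\mathcal C(\mathfrak s)$, where $\mathfrak s$ is the image of $U/\!/A\to\mathbf BA$.

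Take $U=\coprod A/A'$, with $A'$ running over the small subgroups of finite index. This set satisfies the hypothesis, and continues to do so after restriction along any homomorphism $B\to A$. Hence $\mathcal C$ inverts every base change of $\mathfrak s\subset\mathbf BA$. A dense subobject $\mathcal X\subset\mathbf BA$ contains $\mathfrak s$, so $\mathcal C(\mathbf BA)\simeq\mathcal C(\mathfrak s)\simeq\mathcal C(\mathcal X)$.

The general case follows by writing the target as a colimit of representables. The last assertion follows from (2.1). ∎

### 2.3 Extension from tori

Let $\mathbf{ku}$ be the complex analogue of $\mathbf{ko}$. It is a presheaf of $\mathbb E_\infty$-rings. Let $\mathbf{bu}$ and $\mathbf{bsu}$ be the fibres of its maps to $\nabla\tau_{\le0}ku=\mathbb Z$ and to $\nabla\tau_{\le2}ku$. Rank and determinant are surjective on $\pi_0$, so there are cofibre sequences of $\mathbf{ku}$-modules
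$$\mathbf{bu}\to\mathbf{ku}\to\mathbb Z,\qquad\mathbf{bsu}\to\mathbf{bu}\to\mathbf h_2.\tag{2.2}$$
The next Postnikov stage gives a $\mathbf{ku}$-linear map $\mathbf{bsu}\to\mathbf h_4$. On $\mathbf h_2$ and $\mathbf h_4$, the ring $\mathbf{ku}$ acts through $\mathbb Z$. Realification is an isomorphism $\pi_4ku\to\pi_4ko$, so this map is the composite $\mathbf{bsu}\to\mathbf{bspin}\to\mathbf h_4$.

We have $\Omega^\infty\mathbf h_2=\mathbf BS^1$, with value $\widehat A\times BS^1$ at $A$. Complex representations of abelian groups are sums of characters. Hence the inclusion of the line bundles induces an equivalence
$$ku\otimes_{\mathbb S[BS^1]}\mathbb S[\mathbf BS^1]\simeq\mathbf{ku}.\tag{2.3}$$

Let $\mathsf X$ be the discrete presheaf $A\mapsto\widehat A$. There are cofibre sequences
$$\Sigma^2\mathbb Z\to\mathbf h_2\to\mathsf X,\qquad\text{and, on tori,}\qquad\Sigma^2\mathbf h_2\to\mathbf h_4\to\mathrm{Sym}^2\mathsf X.\tag{2.4}$$

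Let $i_!$ be left Kan extension along $i:\mathrm{Tor}\subset\mathrm{Ab}$. The category of maps from $\mathbf BA$ to tori has finite products, so $i_!$ is computed by sifted colimits. It therefore commutes with $\Omega^\infty$ and with tensor products. We call $F$ *extended from tori* if $i_!i^*F\to F$ is an equivalence.

**Lemma 2.2.** *The presheaf $\mathbf{bsu}$ is extended from tori. The map $i_!i^*\mathbf h_4\to\mathbf h_4$ is a dense monomorphism. Its image consists of the components in $\mathrm{Sym}^2\widehat A\subset H^4(BA;\mathbb Z)$.*

*Proof.* Constant presheaves and $\mathbf BS^1$ are extended from tori. By (2.2)–(2.4), so are $\mathbf h_2$, $\mathsf X$, $\mathbf{ku}$ and $\mathbf{bsu}$.

For every $A$ we have $\tau_{\ge2}\mathbf h_4=\Sigma^2\mathbf h_2$. The derived functor $L\mathrm{Sym}^2$ preserves sifted colimits. It therefore remains to examine the resulting map
$$L\mathrm{Sym}^2\widehat A\to\tau_{\le1}\mathbf h_4(\mathbf BA),$$
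which is compatible with cup products.

Write $A=\prod A_a$, with each factor a circle or a finite cyclic group. The source is
$$\bigoplus_a\mathrm{Sym}^2\widehat A_a\ \oplus\ \bigoplus_{a<b}\widehat A_a\otimes^L\widehat A_b .$$
By the Künneth theorem, the target is the same sum, together with one extra summand in $\pi_0$ for each triple of finite factors. If $A$ is small, we can choose a decomposition with at most two finite factors. ∎

## 3. Simply connected groups

First let $G$ be simple and simply connected, with maximal torus $T$. Let $Y$ be the scheme underlying $E_T$. We use Looijenga's theorem over a regular base.

**(F4)** There is an ample $W$-linearized line bundle $\Theta$ on $Y$, trivial along the zero section, with the following properties. It has degree $2$ on the curve $\alpha^\vee(E)$ for each long root $\alpha$. Each reflection acts trivially on the restriction of $\Theta$ to its fixed locus. Locally on $\operatorname{Spec}R_0$, the ring $\bigoplus_kH^0(Y,\Theta^k)^W$ is polynomial on homogeneous generators, whose degrees $a_0,\dots,a_r$ are the comarks of the affine Dynkin diagram.

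Davis [Da, §§3–4] constructs $\Theta$ and proves, in all characteristics, that the spectrum of this ring is an affine space bundle. A smooth positively graded algebra is locally polynomial on homogeneous generators. Their degrees can be read off over $\mathbb C$, where they are given by [Lo].

Let $\mathbb A$ be the spectrum of this ring, and let $\mathcal P=[(\mathbb A\setminus0)/\mathbb G_m]$ be the weighted projective *stack*. Then $\mathbb A\setminus0=\widetilde Y/W$, where $\widetilde Y\to Y$ is the $\mathbb G_m$-torsor defined by $\Theta$. A finite surjection of regular integral schemes is flat. So we obtain a finite faithfully flat map $Y\to\mathcal P$, along which $\mathcal O(1)$ pulls back to $\Theta$.

For the rest of this section, let $G=G_1\times\dots\times G_s\times T'$, with each $G_a$ simple and simply connected and $T'$ a torus. Put $\mathcal P=\mathcal P_1\times\dots\times\mathcal P_s\times Y'$, where $Y'$ underlies $E_{T'}$. Define $T$, $W$, $Y$ and $\widetilde Y$ as products in the same way.

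Let $\mathcal B\in\mathrm{QCoh}(E_T)$ be the algebra corresponding to the dual of $G/T_+$. The next lemma adapts the moment graph argument of [Ga]. It shows that Ganter's comparison map becomes an isomorphism when $Y/W$ is replaced by $\mathcal P$.

**Lemma 3.1.** *The sheaf $\mathcal B$ is even and locally free. The sheaves $\pi_0\mathcal B$ and $\mathcal O_{Y\times_{\mathcal P}Y}$ embed in $\prod_W\mathcal O_Y$, with the same image. The embeddings are restriction to the $T$-fixed points and restriction to the graphs $y\mapsto(y,w^{-1}y)$.*

*Proof.* The Bruhat filtration of $G/T$ has subquotients $S^{V_w}$, where $V_w$ is the sum of the roots $\alpha>0$ with $w^{-1}\alpha<0$. By (F2), $\mathcal B$ is even and locally free of rank $|W|$. Restriction to the fixed points is triangular for this filtration. It is injective, and its determinant has divisor $\frac{|W|}2\sum_{\alpha>0}D_\alpha$.

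The points $w$ and $s_\alpha w$ are joined by a sphere $S^\alpha$. Restricting to its equator shows that the image lies in
$$\mathcal K=\{(f_w):\ f_w=f_{s_\alpha w}\text{ on }D_\alpha\text{ for all }w,\alpha\}.$$

Both sheaves in the statement are locally free, and $Y$ is regular. It suffices to show that both equal $\mathcal K$ at each point $y$ of codimension one.

Distinct divisors $D_\alpha$, $\alpha>0$, meet in codimension two, so $y$ lies on at most one of them. Each $D_\alpha$ is flat over $\mathbb Z$. If $y\in D_\alpha$, then $y$ therefore has characteristic zero, and $D_\alpha$ is reduced at $y$. In this case $(\pi_0\mathcal B)_y\subset\mathcal K_y$ both have colength $|W|/2$. Otherwise both have colength zero. So they are equal.

The fixed locus of $w\in W$ on $Y$ has codimension $\operatorname{rk}(w-1)$. Thus only reflections can be nontrivial elements of the inertia group of $y$. Coroots are primitive in the cocharacter lattice, so the fixed locus of $s_\alpha$ is $D_\alpha$. If $y$ lies on no $D_\alpha$, then $W$ acts freely on $\widetilde Y$ above $y$, and the claim follows.

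If $y\in D_\alpha$, then by (F4) the inertia group above $y$ is $\{1,s_\alpha\}$. Étale locally on $\widetilde Y$ we have $\mathcal O=\mathcal O^{s_\alpha}\oplus t\,\mathcal O^{s_\alpha}$, where $t$ is an anti-invariant equation of $D_\alpha$. Hence
$$\mathcal O\otimes_{\mathcal O^{s_\alpha}}\mathcal O=\{(f,f'):f\equiv f'\bmod t\},$$
which gives $\mathcal K_y$. ∎

**Proposition 3.2.** *For $\mathcal F\in\mathcal C(\mathbf BG)$, the homotopy sheaves of $\mathcal F|_T$ descend naturally to quasi-coherent sheaves $\pi_t\mathcal F$ on $\mathcal P$. They detect equivalences, and $\pi_*\mathbf 1=\mathcal O_{\mathcal P}[u^{\pm1}]$. There is a natural convergent spectral sequence*
$$H^q(\mathcal P,\pi_t\mathcal F)\Rightarrow\pi_{t-q}\,\mathrm{map}(\mathbf 1,\mathcal F).$$

*Proof.* A small group is topologically generated by two elements. Any two commuting elements of $G$ lie in a common maximal torus [Bo]. So the image of $\mathbf BT\to\mathbf BG$ is dense. Let $X_n=(G/T)^n/\!/T$ be the Čech nerve of this map. Lemma 2.1 gives $\mathcal C(\mathbf BG)=\operatorname{Tot}\mathcal C(X_\bullet)$.

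A $W$-invariant affine open $U\subset Y$ defines an idempotent algebra $e_U$ in $\mathcal C(X_0)=\mathrm{QCoh}(E_T)$. Two homomorphisms $A\to T$ that are conjugate in $G$ are conjugate under $W$. So the two pullbacks of $e_U$ to $X_1$ agree. Idempotent algebras form a poset, and hence $e_U$ descends to $\mathcal C(\mathbf BG)$.

Let $B^n$ be the endomorphism ring of $e_U$ in $\mathcal C(X_n)$. By (F2), $B^n=\Gamma(U,\mathcal B^{\otimes n})$. The unit of $\mathcal C(X_n)$ is compact, because $(G/T)^n$ is a finite $T$-complex. Thus
$$\mathrm{Mod}(B^n)\to\mathrm{Mod}_{e_U}\,\mathcal C(X_n)$$
is fully faithful for all $n$. It is an equivalence for $n=0$. Taking totalizations gives
$$\mathrm{Mod}_{e_U}\,\mathcal C(\mathbf BG)\simeq\operatorname{Tot}\mathrm{Mod}(B^\bullet).$$

Restriction to the Čech nerve of $\mathbf BT\to\mathbf BN_G(T)$ embeds the cosimplicial ring $\pi_0B^\bullet$ in $\mathcal O(W^\bullet\times U)$. By Lemma 3.1, its image is the ring of functions on the Čech nerve of $U\to\mathcal P$. In particular all coface maps are flat. So the homotopy groups of an object of $\operatorname{Tot}\mathrm{Mod}(B^\bullet)$ form a descent datum.

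Now cover $Y$ by finitely many such $U$. The descent data glue to the sheaves $\pi_t\mathcal F$. The spectral sequence is that of the resulting double Čech resolution. It converges because $\mathcal P$ has finite quasi-coherent cohomological dimension. ∎

An invertible object of $\mathrm{QCoh}(E_T)$ is locally a shift of the structure sheaf, because $Y$ is regular [BR]. We also have
$$\pi_0\mathrm{Pic}(\mathcal P)=\mathbb Z^s\oplus\pi_0\mathrm{Pic}(Y').$$
Indeed, an equivariant line bundle extends across the vertices of the affine cones, which have codimension at least two, and the graded Nakayama lemma then applies.

Consequently, if $\mathcal F\in\mathrm{Pic}(\mathbf BG)$ is trivial on $\mathbf BT'$, then $\pi_*\mathcal F\cong\mathcal O(k_1,\dots,k_s)[u^{\pm1}]$. We call $(k_1,\dots,k_s)$ its *degree*. The integer $k_a$ is half the degree of $\pi_0\mathcal F$ on $\alpha^\vee(E)$, for $\alpha$ a long root of $G_a$.

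**Corollary 3.3.** *The fibre of $\mathrm{Pic}(\mathbf BG)\to\mathrm{Pic}(\mathbf BT')$ is discrete, and the degree embeds it in $\mathbb Z^s$.*

*Proof.* Let $\mathcal F$ be a point of the fibre of degree zero. Since $H^*(\mathcal P,\mathcal O)\cong H^*(Y',\mathcal O)$, the spectral sequence shows that
$$\mathrm{map}(\mathbf 1,\mathcal F)\to\mathrm{map}(\mathbf 1,\mathcal F|_{T'})$$
is an equivalence. So the given trivialization on $\mathbf BT'$ has a contractible space of extensions to maps $\mathbf 1\to\mathcal F$. On $\pi_0$, such an extension is a global function on $\mathcal P$, hence an element of $R_0$. This element is a unit, as one sees on $Y'$. So the extension is an equivalence. ∎

**Proposition 3.4.** *Let $F$ be $\mathbf{bspin}$ or $\mathbf{bsu}$. For every torus $T'$, the space $\mathrm{Map}(F\otimes\Sigma^\infty_+\mathbf BT',\mathbf{pic})$ is discrete and infinite cyclic, generated by the pullback of $j$.*

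*Proof.* We treat $\mathbf{bspin}$. For $\mathbf{bsu}$, replace $O(n)$ and $Spin(n)$ by $U(n)$ and $SU(n)$.

Invert the trivial representation in the commutative monoid $\coprod_n\mathbf BO(n)$. The cyclic permutation of $\mathbb R^3$ is homotopic to the identity, so the result is the telescope $\mathbb Z\times\operatorname{colim}\mathbf BO(n)$. The fibre of its map to $\Omega^\infty\nabla\tau_{\le2}ko$ is a commutative monoid, with underlying presheaf $M=\operatorname{colim}\mathbf BSpin(n)$.

The group completion of $M$ is $\mathbf{bspin}$. To see this at a group $A$, note that spin representations are cofinal among all representations, since $4V$ is spin. So the group completion is computed by a telescope on spin representations, and this filtered colimit commutes with the fibre.

By Corollary 3.3, the space $\mathrm{Map}_*(M^s,\mathrm{Pic}(-\times\mathbf BT'))$ is discrete and embeds in $\mathbb Z^s$. The same limit description as in (2.1) now shows that the space of monoid maps is discrete and embeds in $\mathbb Z$.

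On the coroot circle of a long root, the defining representation is $L\oplus L^{-1}$ plus a trivial summand. Its Thom sheaf has degree $2$ on $E$. So $j$ has degree $1$. ∎

## 4. Two vanishing criteria

In Sections 4 and 5 all presheaves are on Tor.

Put $\mathcal O(T)=\Gamma(E_T,\mathcal O)$. This is a perfect $R$-module, and $\mathcal O(T\times T')=\mathcal O(T)\otimes_R\mathcal O(T')$. So
$$H(\mathcal X)=\operatorname*{colim}_{\mathbf BT\to\mathcal X}\mathcal O(T)^\vee$$
defines a symmetric monoidal left adjoint from presheaves of spaces to $R$-modules. For a presheaf of spectra $F$, write $H(F)=H(\Omega^\infty F)$. This is an $\mathbb E_\infty$-$R$-algebra, and by adjunction
$$\mathrm{Map}_{\mathrm{CAlg}_R}(H(F),R')\simeq\mathrm{Map}\big(F,gl_1(\mathcal O\otimes_RR')\big).\tag{4.1}$$
In particular $H$ takes colimits of presheaves of spectra to colimits of algebras.

For a prime $\mathfrak p\subset R_0$, let $\kappa$ be the quotient of the strict henselization $R^{sh}_{\mathfrak p}$ by a regular system of parameters. It admits a homotopy associative product [St], and $\pi_*\kappa=\Bbbk[u^{\pm1}]$ with $\Bbbk$ a separably closed field. We use three standard facts.

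- An $R$-module $M$ vanishes if $M\otimes_R\kappa=0$ for every $\mathfrak p$. To see this, consider a minimal prime in the support of $\pi_*M$.
- We have $M\otimes_R\kappa=0$ if and only if $\mathrm{map}_R(M,\kappa)=0$.
- The spectrum $\kappa$ has the Bousfield class of $H\mathbb Q$, $K(1)$ or $K(2)$. These cases occur when $E_\Bbbk$ has characteristic zero, is ordinary, or is supersingular, respectively.

Call $F$ *$\kappa$-acyclic* if $R\to H(F)$ becomes an equivalence after tensoring with $\kappa$. A constant presheaf $M$ is $\kappa$-acyclic exactly when the space $\Omega^\infty M$ is.

**Lemma 4.1.** *The $\kappa$-acyclic presheaves are closed under colimits, under extensions, and under tensoring with arbitrary connective presheaves.*

*Proof.* The presheaf $F$ is $\kappa$-acyclic if and only if the spaces (4.1) are contractible for all $\kappa$-local $R'$. This condition is closed under colimits and extensions. Replacing $F$ by $F\otimes\Sigma^\infty_+\mathbf BT$ amounts to replacing $R'$ by $\mathcal O(T)\otimes_RR'$, which is again $\kappa$-local. Finally, the presheaves $\Sigma^\infty_+\mathbf BT$ generate under colimits. ∎

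### 4.1 Heights zero and one

The homotopy category of Tor is the category of lattices. So there is a product-preserving functor sending $\mathbf BT$ to the space $T=K(\Lambda,1)$, where $\Lambda$ is the cocharacter lattice. Extend it by colimits:
$$\mathrm{ev}(\mathcal X)=\operatorname*{colim}_{\mathbf BT\to\mathcal X}T.$$

Equivalently, $\mathrm{ev}(\mathcal X)$ is the colimit of the spaces $\mathcal X(\mathbf BT)$ over pairs $(\mathbf BT,\ t\in T)$. The category of such pairs has finite products, so this colimit is sifted. We use the same sifted colimit to define $\mathrm{ev}$ on presheaves of spectra, rings and modules. Then $\mathrm{ev}$ commutes with colimits, $\Omega^\infty$, relative tensor products and $L\mathrm{Sym}^2$. It sends a constant presheaf to its value.

**Lemma 4.2.** *Suppose that $E_\Bbbk$ is not supersingular. If $\mathrm{ev}(F)$ is a $3$-connective $\mathbb Z$-module with torsion homotopy groups, then $F$ is $\kappa$-acyclic.*

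*Proof.* Put $\mathcal X=\Omega^\infty F$. The space $\mathrm{ev}(\mathcal X)$ is rationally acyclic. It is also $K(1)$-acyclic, because $K(\mathbb Z,3)$ is [RW] and $\mathrm{ev}(F)$ is built from $\Sigma^3\mathbb Z$ by colimits. Write $Y=\Lambda\otimes E_\Bbbk$.

*Characteristic zero.* Embed $\Bbbk$ in $\mathbb C$, and choose a surjective homomorphism $E(\mathbb C)\to S^1$. We obtain maps, natural in $\Lambda$,
$$C^*(T;\mathbb C)\to C^*(Y(\mathbb C);\mathbb C)\to R\Gamma(Y_{\mathbb C},\mathcal O).$$
The cohomology at both ends is exterior on $H^1$. A nonzero real class in $H^1(E(\mathbb C))$ has nonzero $(0,1)$-part. So the composite is an equivalence.

Define $H^+(\mathcal X)$ like $H(\mathcal X)$, but using the duals over $\tau_{\ge0}R$ of the perfect modules $\Gamma(E_T,\tau_{\ge0}\mathcal O)$. These duals are connective, and $H^+(\mathcal X)[u^{-1}]=H(\mathcal X)$. By the preceding paragraph,
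$$H^+(\mathcal X)\otimes_{\tau_{\ge0}R}\mathbb C\simeq C_*(\mathrm{ev}\,\mathcal X;\mathbb C)\simeq\mathbb C.$$
Thus the reduced part of $H^+(\mathcal X)\otimes_{\tau_{\ge0}R}\tau_{\ge0}\kappa$ is connective and vanishes modulo $u$. So it vanishes. Now invert $u$.

*The ordinary case.* Let $p$ be the characteristic. Iterated Verschiebung gives a tower of étale isogenies $E_n\to E_\Bbbk$ with kernels $\mathbb Z/p^n$. Tensoring with $\Lambda$ gives $\Lambda/p^n$-torsors over $Y$, functorial in $\Lambda$.

The sheaf of spectra $\mathcal O\otimes_R\kappa$ on the étale site of $Y$ receives a map from the constant sheaf $\kappa$. This map is natural in $\mathbf BT$, since $E_T$ is a functor to spectral schemes over $R$. The torsors therefore give natural maps
$$(\tau_{\le m}\kappa)^{T}\longleftarrow\operatorname*{colim}_n\,(\tau_{\le m}\kappa)^{B(\Lambda/p^n)}\longrightarrow\Gamma\big(Y_{\text{ét}},\tau_{\le m}(\mathcal O\otimes_R\kappa)\big).$$

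We claim that both are equivalences. The coefficients are bounded above, so it suffices to check the Postnikov layers. There the maps are
$$H^*(T;\Bbbk)\leftarrow\operatorname*{colim}_nH^*(\Lambda/p^n;\Bbbk)\to H^*(Y,\mathcal O).$$
All three are exterior algebras on $H^1$, and the left map is an isomorphism on $H^1$. So is the right map, because by Artin–Schreier theory the nontrivial $\mathbb Z/p$-cover of $E_\Bbbk$ has nonzero class in $H^1(E_\Bbbk,\mathcal O)$.

Taking the limit over $m$ gives a natural equivalence $\mathcal O(T)\otimes_R\kappa\simeq\kappa^T$. Hence
$$\mathrm{map}_R(H(\mathcal X),\kappa)\simeq\kappa^{\mathrm{ev}(\mathcal X)}\simeq\kappa,$$
which proves the lemma. ∎

### 4.2 Height two

A functor on lattices is *polynomial* if its cross effects vanish in sufficiently high order. Polynomial functors to abelian groups are closed under subquotients and extensions.

**Lemma 4.3.** *Suppose that $E_\Bbbk$ is supersingular. Let $F$ be a presheaf of connective $\mathbb Z$-modules that vanishes at the trivial group. If each $\pi_nF$ is a polynomial functor of $\widehat T$, then $F$ is $\kappa$-acyclic.*

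*Proof.* **Step 1: $\mathsf X$ is $\kappa$-acyclic.** Let $p$ be the characteristic. Since $E_\Bbbk[p]$ is infinitesimal, the sheaf $\mathcal O_{E[p]}\otimes_R\kappa$ is complete along the zero section. Under (F2), completion along the zero section is Borel completion. So the natural map
$$\Gamma(E[p],\mathcal O)\otimes_R\kappa\to\kappa^{BC_p}\tag{4.2}$$
is an equivalence.

On Ab, the Čech nerve of $p:\mathbf BS^1\to\mathbf BS^1$ has terms $\mathbf B(C_p^n\times S^1)$. The functor $A\mapsto E_A$ carries it to the Čech nerve of the faithfully flat map $p:E\to E$. Its restriction to Tor has terms $BC_p^n\times\mathbf BS^1$, with the first factor constant. The realization of this restriction is $\Omega^\infty\mathbf h_2'$, where $\mathbf h_2'\subset\mathbf h_2$ is the preimage of $p\mathsf X$.

By (4.2) and faithfully flat descent, $H(\mathbf h_2')\to H(\mathbf h_2)$ induces an equivalence on $\mathrm{map}_R(-,\kappa)$. It is therefore a $\kappa$-equivalence. Dividing both presheaves by $\Sigma^2\mathbb Z$, we see that $p:\mathsf X\to\mathsf X$ induces a $\kappa$-equivalence on $H$. Hence so does $\mathsf X\to\mathsf X[1/p]$.

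Now $\mathsf X[1/p]$ is the cofibre of $\Sigma^2\mathbb Z[1/p]\to\mathbf h_2[1/p]$. The first presheaf is $\kappa$-acyclic because $K(\mathbb Z[1/p],2)$ is acyclic modulo $p$. The second is $\kappa$-acyclic because multiplication by $p$ on $E$ acts as zero on $H^1(E_\Bbbk,\mathcal O)$. This proves Step 1.

**Step 2: every polynomial functor $P$ from lattices to connective spectra with $P(0)=0$ is $\kappa$-acyclic.** We use the usual induction on the degree $n$.

The cross effect $\mathrm{cr}_nP$ is additive in each variable. Connective multi-additive functors are generated under colimits by $M_1\otimes_{\mathbb S}\dots\otimes_{\mathbb S}M_n$, since this functor corepresents evaluation at $(\mathbb Z,\dots,\mathbb Z)$. By Step 1 and Lemma 4.1, $\mathrm{cr}_nP(\mathsf X,\dots,\mathsf X)$ is $\kappa$-acyclic.

The fold map
$$\mathrm{cr}_nP(\mathsf X,\dots,\mathsf X)_{h\Sigma_n}\to P(\mathsf X)$$
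is an equivalence on $n$-th cross effects. Its cofibre is therefore connective, vanishes at $0$, and has degree less than $n$. Induction and Lemma 4.1 complete the step.

**Step 3.** The space $K(\mathbb Z,4)$ is $K(2)$-acyclic [RW]. The $\mathbb Z$-module $\tau_{\ge4}F$ is a colimit of presheaves $\Sigma^4\mathbb Z\otimes F'$ with $F'$ connective. So it is $\kappa$-acyclic. The remaining four Postnikov layers of $F$ are $\kappa$-acyclic by Step 2. ∎

## 5. Construction of the twists

**Lemma 5.1.** *The spectra $\mathrm{ev}(\mathbf h_4)$ and $\mathrm{ev}(\mathbf{bsu})$ are $5$-connective and have torsion homotopy groups.*

*Proof.* Since $\Omega^\infty\mathbf h_2=\mathbf BS^1$, we have $\mathrm{ev}(\mathbf h_2)=\Sigma\mathbb Z$. Any map $\Sigma^2\mathbb Z\to\Sigma\mathbb Z$ is null, so (2.4) gives $\mathrm{ev}(\mathsf X)=\Sigma\mathbb Z\oplus\Sigma^3\mathbb Z$.

By décalage, $L\mathrm{Sym}^2(\Sigma\mathbb Z)=0$ and $L\mathrm{Sym}^2(\Sigma^3\mathbb Z)=\Sigma^5\mathbb Z/2$. So the second sequence in (2.4) gives a cofibre sequence
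$$\Sigma^3\mathbb Z\to\mathrm{ev}(\mathbf h_4)\to\Sigma^4\mathbb Z\oplus\Sigma^5\mathbb Z/2.$$
The map $\Sigma^2\mathbf h_2\to\mathbf h_4$ factors through the cup product $\mathbf h_2\otimes_{\mathbb Z}\mathbf h_2\to\mathbf h_4$. Since $\mathrm{ev}(\mathbf h_2\otimes_{\mathbb Z}\mathbf h_2)=\Sigma^2\mathbb Z$, the first map above is zero on $\pi_3$. The boundary map $\mathbb Z\to\mathbb Z$ is thus surjective, hence bijective. So $\mathrm{ev}(\mathbf h_4)=\Sigma^5\mathbb Z/2$.

By (2.3) and the nullity of $\Sigma^2\mathbb Z\to\Sigma\mathbb Z$, we have
$$\mathrm{ev}(\mathbf{ku})=D\otimes\Sigma^\infty_+S^1,\qquad D=ku\otimes_{\mathbb S[BS^1]}\mathbb S.$$
The Bott class $\beta$ comes from the augmentation ideal of $\pi_2\mathbb S[BS^1]$, so it is zero in the ring $D$. Also $D/\beta=\mathbb Z\otimes\Sigma^\infty_+K(\mathbb Z,3)$. We obtain exact sequences
$$0\to\pi_nD\to H_n(K(\mathbb Z,3);\mathbb Z)\to\pi_{n-3}D\to0.$$
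The middle groups are $\mathbb Z,0,0,\mathbb Z,0$ for $0\le n\le4$, and are finite for $n\ge5$. Hence $\pi_0D=\mathbb Z$, the groups $\pi_nD$ vanish for $1\le n\le4$, and the remaining groups are finite.

It follows that $\mathrm{ev}(\mathbf{bu})$ has $\pi_1=\mathbb Z$, and that its other homotopy groups are finite and lie in degrees at least $5$. The map $\Omega^\infty\mathbf{bu}\to\Omega^\infty\mathbf h_2$ has the section $L\mapsto L-1$. So $\mathrm{ev}(\mathbf{bu})\to\Sigma\mathbb Z$ is an isomorphism on $\pi_1$. Its fibre is $\mathrm{ev}(\mathbf{bsu})$. ∎

**Theorem 5.2.** *For presheaves on Tor, the map $\mathrm{Map}(\mathbf h_4,\mathbf{pic})\to\mathrm{Map}(\mathbf{bsu},\mathbf{pic})$ is an equivalence.*

*Proof.* The map $\mathbf{bsu}\to\mathbf h_4$ factors as
$$\mathbf{bsu}\to N:=\mathbb Z\otimes_{\mathbf{ku}}\mathbf{bsu}\to\mathbf h_4,$$
where the second map is $\mathbb Z$-linear. We show that $\mathrm{Map}(-,\mathbf{pic})$ inverts both maps.

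*The first map.* By Lemma 2.2, Proposition 3.4 for $\mathbf{bsu}$ also holds on Tor. It says that the connective internal mapping object from $\mathbf{bsu}$ to $\mathbf{pic}$ is the constant presheaf $\mathbb Z$. So for any connective $F$,
$$\mathrm{Map}(F\otimes\mathbf{bsu},\mathbf{pic})\simeq\mathrm{Hom}(\pi_0F,\mathbb Z).$$
A map to the constant presheaf $\mathbb Z$ is determined by its value at the trivial group. So this space is contractible whenever $\pi_0F$ vanishes at the trivial group.

This applies to $F=\mathbf{bu}\otimes\mathbf{ku}^{\otimes n}$. By the bar construction, $\mathrm{Map}(\mathbf{bu}\otimes_{\mathbf{ku}}\mathbf{bsu},\mathbf{pic})$ is contractible. Now use the cofibre sequence
$$\mathbf{bu}\otimes_{\mathbf{ku}}\mathbf{bsu}\to\mathbf{bsu}\to N.$$

*The second map.* Let $I\subset\mathbb Z[\widehat T]$ be the augmentation ideal. At a torus $T$ we have $\pi_0\mathbf{bsu}=I^2$, and so $\pi_0N=I^2/I^3$. The map to $\pi_0\mathbf h_4=\mathrm{Sym}^2\widehat T$ sends $(L-1)(L'-1)$ to $c_1(L)c_1(L')$, and is an isomorphism. Also $\pi_1\mathbf h_4=H^3(BT;\mathbb Z)=0$. Hence the cofibre of $N\to\mathbf h_4$ is $2$-connective. Write it as $\Sigma^2C$, with $C$ a presheaf of connective $\mathbb Z$-modules.

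We claim that $C$ is $\kappa$-acyclic for every $\kappa$.

By Lemma 5.1, both $\mathrm{ev}(\mathbf h_4)$ and $\mathrm{ev}(N)=\mathbb Z\otimes_{\mathrm{ev}(\mathbf{ku})}\mathrm{ev}(\mathbf{bsu})$ are $5$-connective and torsion. So $\mathrm{ev}(C)$ is $3$-connective and torsion. Lemma 4.2 proves the claim away from the supersingular points.

At the trivial group, $N=\mathbb Z\otimes_{ku}\Sigma^4ku=\Sigma^4\mathbb Z$, so $C$ vanishes there. The Künneth spectral sequence for $\mathbb Z\otimes_{\mathbf{ku}}\mathbb Z$ starts from
$$\mathrm{Tor}^{\mathbb Z[\widehat T][\beta]}(\mathbb Z,\mathbb Z)=\textstyle\bigwedge^*(\widehat T\oplus\mathbb Z),$$
with $\widehat T$ in total degree $1$ and $\mathbb Z$ in total degree $3$. So each homotopy group of $\mathbb Z\otimes_{\mathbf{ku}}\mathbb Z$ is polynomial in $\widehat T$. By (2.2) and (2.4), the same holds for $N$, for $\mathbf h_4$, and hence for $C$. Lemma 4.3 proves the claim at the supersingular points.

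Therefore $H(C)\simeq R$. Since $\Omega\,\mathbf{pic}=gl_1\mathcal O$, formula (4.1) gives
$$\mathrm{Map}(\Sigma C,\mathbf{pic})\simeq\mathrm{Map}(C,gl_1\mathcal O)\simeq\mathrm{Map}_{\mathrm{CAlg}_R}(R,R)\simeq *.$$
The cofibre sequence $\Sigma C\to N\to\mathbf h_4$ finishes the proof. ∎

## 6. Proofs of the main results

### Proof of Theorem A

We return to presheaves on Ab. Consider the maps
$$\mathrm{Map}(\mathbf h_4,\mathbf{pic})\to\mathrm{Map}(\mathbf{bspin},\mathbf{pic})\to\mathrm{Map}(\mathbf{bsu},\mathbf{pic}).\tag{6.1}$$
Over a chart, the composite is an equivalence by Theorem 5.2 and Lemmas 2.1 and 2.2. By Proposition 3.4, the second map is an equivalence, and both its terms are the discrete group $\mathbb Z\cdot j$. These identifications are compatible with maps of charts. Since $\mathcal M_{ell}$ is connected, descent gives the same statements over TMF. We work over TMF from now on.

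Put
$$\mathbf h'=\mathbf{bspin}/\mathbf{bstring},\qquad\mathbf q'=\mathbf{ko}/\mathbf{bstring}.$$
These are the unions of components of $\mathbf h_4$ and of $\nabla\tau_{\le4}ko$ that are hit by virtual spin representations and by virtual representations, respectively. The space of null-homotopies of $j|_{\mathbf{bstring}}$ is the fibre over $j$ of each of the maps
$$\mathrm{Map}(\mathbf h',\mathbf{pic})\to\mathrm{Map}(\mathbf{bspin},\mathbf{pic}),\qquad\mathrm{Map}(\mathbf q',\mathbf{pic})\to\mathrm{Map}(\mathbf{ko},\mathbf{pic}).$$

The complex virtual representations $(L-1)(L'-1)$ realize generators of $\mathrm{Sym}^2\widehat A$. So $\mathbf h'\subset\mathbf h_4$ is dense, by Lemma 2.2. By Lemma 2.1 and (6.1), the first map is an equivalence. This proves (1).

The inclusion $\mathbf q'\subset\nabla\tau_{\le4}ko$ is also dense. Every rank and every class $w_1$ is realized by a virtual representation. The group $H^2(BA;\mathbb F_2)$ is spanned by reductions of first Chern classes and by products of classes of degree one. These are the classes $w_2$ of the oriented virtual representations $L-\mathbb C$, for complex lines $L$, and $(L-1)(L'-1)$, for real lines $L,L'$. Any remaining class comes from $H^4(BA;\mathbb Z)$, and is realized when $A$ is small. Lemma 2.1 and (1) now give (2).

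The restriction of $\mathcal L$ to $\mathbf h_4$ maps to the generator $j$ under (6.1). This proves (3). ∎

### Proof of Theorem B

On the coroot circle of a long root, $c$ restricts to $c_1(L)^2=\lambda(L\oplus L^{-1})$. So $\mathcal L(c)$ restricts there to $\mathrm{TMF}\otimes\Sigma^{-4}S^{L\oplus L^{-1}}$, which has degree $2$ on $E$. Hence, over each chart,
$$\pi_*\mathcal L(kc)\cong\mathcal O_{\mathcal P}(k)[u^{\pm1}].$$

We have $\sum a_i=g$, and $n_k$ is the number of monomials of degree $k$ in variables of degrees $a_0,\dots,a_r$. The usual Čech computation on a weighted projective stack gives the following.

- For $k\ge0$, the only nonzero cohomology group of $\mathcal O(k)$ is $H^0=H^0(Y,\Theta^k)^W$. It is projective of rank $n_k$, and equals $R_0$ when $k=0$.
- For $-g<k<0$, all cohomology vanishes.
- For $k\le-g$, the only nonzero group is $H^r$. It is projective of rank $n_{-k-g}$.

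So the spectral sequence of Proposition 3.2 collapses. The result is compatible with étale base change, and defines a perfect quasi-coherent sheaf on $\mathcal M^{or}_{ell}$. Its global sections are $\mathrm{TMF}^G(k)$. All the assertions now follow from (F3). ∎

### Proof of Corollary C

(1) At the trivial group, Theorem A gives a null-homotopy of $\tau_{\ge8}ko\to\mathrm{pic}(\mathrm{TMF})$. This is an $\mathbb E_\infty$-map $\sigma:MString\to\mathrm{TMF}$ [ABGHR].

By [AHS], a map of homotopy ring spectra $MU\langle6\rangle\to R$ is determined by its Thom class for $\prod_{a=1}^3(1-L_a)$ over $(\mathbb{CP}^\infty)^3$. This class trivializes the line bundle of the theorem of the cube on the formal completion of $E^3$. It is normalized at the origin.

For $\sigma$, Theorem A applied to the group $(S^1)^3$ extends this trivialization to all of $E^3$. A trivialization on $E^3$ is determined by its value at the origin. So it is the canonical cubical structure, which defines the orientation of [AHS]. That orientation realizes the Witten genus. Since $\pi_*MU\langle6\rangle\to\pi_*MString$ is rationally surjective, so does $\sigma$.

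(2) Let $G=F_4$ and $P=\mathbb OP^2=F_4/Spin(9)$, and put $Q=\Omega^\infty\tau_{\le4}ko$. Since $P$ is $7$-connected, the class of $TP$ in $\mathrm{Map}(P_{hG},Q)$ is pulled back from a map $\tau:BG\to Q$. The tangent representation is the spin representation of $Spin(9)$, with weights $\frac12(\pm x_1\pm\dots\pm x_4)$. Its class $\lambda$ is $\sum x_a^2=2c$. So $\tau\simeq16+2c$.

Theorem A gives a twisted Thom class $\mathrm{TMF}\otimes P^{-TP}\to\mathcal L(-\tau)$ in $\mathcal C(\mathbf BG)$. Compose it with the equivariant Pontryagin–Thom collapse:
$$\mathbf 1\to\mathrm{TMF}\otimes P^{-TP}\to\mathcal L(-\tau).\tag{6.2}$$
This is an element of $\pi_{16}\mathrm{TMF}^G(-2)$. The dual Coxeter number of $F_4$ is $9$, so this group is zero by Theorem B.

Let $M\to B$ be the given bundle, and put $m=\dim M$. Since $\mathrm{Map}(B,Q)\simeq\mathrm{Map}(M,Q)$, the string structure on $M$ is pulled back from a path between $[TB]+\tau$ and the constant map $m$. Pull (6.2) back to $B$, tensor with $S^{-TB}$, apply this path, and take the colimit over $B$. We find that the composite
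$$B^{-TB}\to M^{-TM}\to\Sigma^{-m}\mathrm{TMF}$$
is null. The first map is the fibrewise collapse. The second is the Thom class of $M$, because $\mathcal L$ is multiplicative. Precomposing with the collapse $\mathbb S\to B^{-TB}$ gives $\sigma(M)=0$. ∎
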